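\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\caP}{\mathcal P}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Homology of the Plane Cremona Group\\ and del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
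\maketitle

{\bf Abstract.}
We determine the rational homology of the plane Cremona group in {\em all}
degrees when the ground field is the algebraic closure of a finite field.
It vanishes outside degrees $0$, $6$ and $8$. In degrees $6$ and $8$ it is
infinite dimensional, and we describe it in terms of cubic surfaces and of
del Pezzo surfaces of degree one. Over any algebraically closed field we
construct explicit cycles in these two degrees from Mordell--Weil groups.
As an application, the homology of the complex Cremona group with finite
coefficients is uncountable, and the analogue of Milnor's isomorphism
conjecture fails for this group. We close with some problems about the
complex case, where our results are partial.

\section{Introduction}

In 1983 Milnor \cite{Mi} conjectured that making a Lie group discrete does
not change the homology of its classifying space with finite coefficients.
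In the same year Suslin \cite{Su} proved that the $K$-theory of an
algebraically closed field with finite coefficients is rigid: it does not
grow in algebraically closed extensions. Rational homology is simplest over
$\overline\F_p$. There every linear algebraic group is locally finite, and
hence rationally acyclic.

The plane Cremona group $\Cr_2(k)$ is the group of birational
transformations of $\PP^2$ over an algebraically closed field $k$. By the
theorem of Noether and Castelnuovo it is generated by linear algebraic
groups, so it is natural to ask for its homology as a discrete group. For
$k=\C$ the group is perfect \cite{CD} but not simple \cite{CL}, and its
second homology was studied by He \cite{He} in response to a question of
Dolgachev. We know of no computation in higher degrees.

Our answer is stated in terms of smooth del Pezzo surfaces. An
{\em orientation} of such a surface $S$ is a generator $o$ of the top
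exterior power of $\Pic S$. We call $S$ {\em orientable} if all its
automorphisms preserve $o$. For $0\le r\le 8$ let $C_r$ be the $\Q$-vector
space generated by the isomorphism classes $[S,o]$ of oriented del Pezzo
surfaces of degree $9-r$, subject to $[S,-o]=-[S,o]$. It has a basis indexed
by the set $\caD_r$ of isomorphism classes of orientable surfaces of degree
$9-r$. If $E\subset S$ is a $(-1)$-curve, let $S_E$ be its contraction, and
define the orientation $o/E$ of $S_E$ by $o=(o/E)\wedge E$. Put
\begin{equation}\label{bdry}
\partial[S,o]=\sum_E\,[S_E,o/E].
\end{equation}

\begin{thm}\label{main}
Let $k=\overline\F_p$. Then $H_i(\Cr_2(k);\Q)=0$ for $i\ne0,6,8$. Moreover
$H_8(\Cr_2(k);\Q)\cong C_8$, and there is an exact sequence
$$0\longrightarrow H_6(\Cr_2(k);\Q)\longrightarrow C_6
\stackrel{\partial}{\longrightarrow} C_5\longrightarrow0 .$$
\end{thm}

The homology in degrees $6$ and $8$ is large in every characteristic.

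\begin{thm}\label{big}
Let $k$ be any algebraically closed field.
\begin{description}
\item[{\rm(a)}] The free abelian group on $\caD_8$ is a direct summand of
$H_8(\Cr_2(k);\Z)$. A basis is given by the fundamental classes of
Mordell--Weil groups of rational elliptic surfaces.
\item[{\rm(b)}] For any coefficient field $\F$, both $H_6(\Cr_2(k);\F)$ and
$H_8(\Cr_2(k);\F)$ have dimension $|k|$, the cardinality of $k$.
\end{description}
\end{thm}

In particular rigidity fails for $\overline\Q\subset\C$. Blanc and Furter
\cite{BF} made $\Cr_2(\C)$ a topological group by means of the Euclidean
topology, so we can also ask Milnor's question for it.

\begin{cor}\label{milnor}
For every prime $\ell$ the comparison map
$$H_8(B\Cr_2(\C)^{\rm discrete};\Z/\ell)\longrightarrow
H_8(B\Cr_2(\C)^{\rm Euclidean};\Z/\ell)$$
has a kernel of uncountable dimension.
\end{cor}

The proofs use a contractible complex whose vertices are del Pezzo surfaces
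and conic bundles. It comes from the approach to the Sarkisov program
through adjoint divisors, due to Shokurov, Hacon--McKernan \cite{HM} and
Kaloghiros \cite{Ka}. Lamy and Zimmermann \cite{LZ} proved that such a
complex is simply connected, and its higher cells are the syzygies of
\cite{He}. We claim no novelty for the complex, but \S\ref{complex} proves
everything we need about it.

There are two new steps. In \S\ref{tori} we show that a rational elliptic
surface with irreducible fibres spans an $8$-manifold in the complex. In
\S\ref{27} we show that a $27$-term functional equation, a relative of the
five-term equation of the dilogarithm, has no nonzero rational solution over
$\overline\F_p$. This is an averaging argument in the spirit of Garland
\cite{Ga}.

Throughout, $G=\Cr_2(k)$ and all surfaces are smooth and projective.

\section{Fibrations of rational surfaces}

\subsection{Rational surfaces: a review}\label{review}

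For a rational surface $X$ let $\Eff(X)\subset\Pic(X)\otimes\R$ be the closed
cone of pseudo-effective classes. Its interior consists of the big classes,
and $K_X\notin\Eff(X)$. The following facts hold in all characteristics.

\smallskip
(i) A $K_X$-negative extremal ray is generated by a $(-1)$-curve or by a nef
class. Let $A$ be an ample real class. If $K_X+A$ is not nef, it is negative
on such a ray. If it is nef, it is the pull-back of an ample real class by a
morphism $g:X\to B$ with $g_*\mathcal O_X=\mathcal O_B$. See \cite{KM,Ta}.

(ii) A class has at most one Zariski decomposition $P+N$, where $P$ is nef
and $N$ is an effective divisor whose components are orthogonal to $P$ and
have negative definite intersection matrix. The class is big if and only if
$P^2>0$.

(iii) A del Pezzo surface is $\PP^1\times\PP^1$ or the blow-up of $\PP^2$ in
$r\le8$ points in general position. Its blow-downs are again del Pezzo. For
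$r\ge5$ the marked surfaces of degree $9-r$ form an irreducible variety $M_r$
of dimension $2r-8$. The Weyl group $W(E_r)$ acts on $M_r$ by changing the
marking, and the action is defined over the prime field. The orbits are the
isomorphism classes and the stabilizers are the automorphism groups. See
\cite{De,DO,Ma}.

\smallskip
A general del Pezzo surface of degree $3$ or $1$ is orientable. Indeed, for
$r=6,8$ the kernel of the action of $W(E_r)$ on $M_r$ is a proper normal
subgroup, and every such subgroup lies in the kernel of the determinant. So
each element of determinant $-1$ fixes only a proper closed subset of $M_r$.

\subsection{The poset of fibrations}

A {\em model} is a surface together with an identification of its function
field with $k(\PP^2)$. Any two models are dominated by a third.

\begin{defn}
A {\em fibration} $\sigma=(S,B)$ is a model $S$ with a morphism $g:S\to B$
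such that $g_*\mathcal O_S=\mathcal O_B$, $\dim B\le1$ and $-K_S$ is
$g$-ample. We write $(S',B')\le(S,B)$ if $S$ dominates $S'$ and
$k(B)\subset k(B')$. Let $\caP$ be the poset of fibrations up to isomorphism,
and $|\caP|$ its order complex. For a model $X$, let $\caP(X)$ consist of the
fibrations $(S,B)$ such that $X$ dominates $S$.
\end{defn}

The group $G$ acts on $\caP$. If $B$ is a point, then $S$ is a del Pezzo
surface and the stabilizer of $\sigma$ is $\Aut S$.

The other fibrations are conic bundles over $\PP^1$. They form a downward
closed subset $\caC\subset\caP$. It is the disjoint union of subposets
$\caC_L$, one for each subfield $L=k(B)$, and elements of different $\caC_L$
are incomparable. By Tsen's theorem $G$ permutes these subfields
transitively. The stabilizer of one of them is the Jonqui\`eres group
$$J=\PGL_2(k(t))\rtimes\PGL_2(k).$$

\section{The del Pezzo complex}\label{complex}

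\subsection{Adjoint classes}

Fix a model $X$. For $\sigma=(S,B)\in\caP(X)$ let $F_\sigma\in\Pic X$ be the
class of a fibre of $X\to B$ if $B$ is a curve, and put $F_\sigma=0$
otherwise. Let $V_\sigma$ be the closed cone generated by $F_\sigma$ and the
curves contracted by $X\to S$. Its nonzero generators are linearly
independent, so it is simplicial. Write $V_\sigma^\circ$ for its relative
interior.

An element $\lambda F_\sigma+N$ of $V_\sigma$ is already written as a Zariski
decomposition. Hence $V_\sigma\subset\partial\Eff(X)$. If the element lies in
$V_\sigma^\circ$, then the support of $N$ determines $S$ and
$\lambda F_\sigma$ determines $B$. By (ii) the $V^\circ_\sigma$ are therefore
pairwise disjoint, and
\begin{equation}\label{faces}
V_\tau^\circ\cap V_\sigma\ne\emptyset\iff\sigma\le\tau\iff
V_\tau\text{ is a face of }V_\sigma .
\end{equation}
Let $\Omega(X)$ be the set of ample real classes $A$ with
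$K_X+A\in\partial\Eff(X)$.

\begin{lem}\label{mu}
For each $A\in\Omega(X)$ there is a unique $\mu(A)\in\caP(X)$ such that
$K_X+A\in V^\circ_{\mu(A)}$. The map $\mu$ is surjective and takes finitely
many values near each point. Moreover $\mu(A')\le\mu(A)$ for all
$A'\in\Omega(X)$ close to $A$.
\end{lem}

\begin{proof}
Put $D=K_X+A$. If $D$ is not nef, it is negative on a $K_X$-negative extremal
ray. Since $D$ is pseudo-effective, the ray is generated by a $(-1)$-curve,
which we contract. The image of $A$ is ample, and the image of $D$ is
pseudo-effective and not big. Repeating this we reach $\pi:X\to S$ with
$$D=\pi^*P+\sum_i(1-A\cdot e_i)\,e_i,\qquad A\cdot e_i<1 .$$
Here $P=K_S+\pi_*A$ is nef and not big, and the $e_i$ are the total transforms
of the contracted curves. By (i), $P$ is the pull-back of an ample class
under some $g:S\to B$, and $\dim B\le1$. The class $-K_S=\pi_*A-P$ is
$g$-ample. Thus $\sigma=(S,B)$ is a fibration and $D\in V_\sigma^\circ$.

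The fibration $\sigma$ is determined by the effective integral classes $e_i$
and $F_\sigma$. They satisfy $A\cdot e_i<1$ and
$A\cdot F_\sigma=-K_X\cdot F_\sigma\le2$. As $A$ varies in a compact set of
ample classes there are only finitely many such classes, so $\mu$ takes
finitely many values there. The cones $V_\sigma$ are closed, so all values
$\sigma$ taken close enough to $A$ satisfy $K_X+A\in V_\sigma$. By
\eqref{faces} this means $\sigma\le\mu(A)$.

Finally let $\sigma=(S,B)\in\caP(X)$, with $\pi:X\to S$. Choose $\lambda>0$
such that $-K_S+\lambda\pi_*F_\sigma$ is ample. Choose an effective
$\pi$-exceptional divisor $Z$ such that $-Z$ is $\pi$-ample. For small
$\epsilon>0$ the class $A=-\pi^*K_S+\lambda F_\sigma-\epsilon Z$ is ample.
Every contracted curve has a positive coefficient in $K_X-\pi^*K_S$, so
$K_X+A\in V_\sigma^\circ$.
\end{proof}

\begin{prop}\label{contr}
The spaces $|\caP(X)|$, $|\caP|$ and $|\caC_L|$ are contractible.
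\end{prop}

\begin{proof}
Give a poset $Q$ the topology whose open sets are the downward closed sets.
Consider the map $|Q|\to Q$ that sends the open simplex
$\sigma_0<\dots<\sigma_j$ to $\sigma_0$. By McCord's theorem \cite{Mc} it is
a weak homotopy equivalence. So $|Q|$ is contractible if this map factors
through a contractible space.

The function $s(A)=\max\{s:A+sK_X\in\Eff(X)\}$ on the ample cone is finite,
positive and concave, hence continuous. The map $A\mapsto A/s(A)$ retracts
the ample cone onto $\Omega(X)$, so $\Omega(X)$ is contractible. By
Lemma~\ref{mu} the map $\mu:\Omega(X)\to\caP(X)$ is continuous.

Choose $A_\sigma\in\mu^{-1}(\sigma)$ for every $\sigma$, and extend this
choice affinely over the simplices of $|\caP(X)|$. By \eqref{faces}, a point
of the open simplex $\sigma_0<\dots<\sigma_j$ goes to an ample class $A$ with
$K_X+A\in V_{\sigma_0}^\circ$. Thus McCord's map factors through $\Omega(X)$,
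and $|\caP(X)|$ is contractible. So is the directed union $|\caP|$.

Now let $X$ dominate a member of $\caC_L$, with fibre class $F$. Let
$\Omega_L(X)$ be the set of ample $A$ such that $K_X+A=\lambda F+N$ with
$\lambda>0$, $N$ effective and $F\cdot N=0$. It is a convex subset of
$\Omega(X)$, and it contains $A_\sigma$ for every $\sigma\in\caC_L\cap\caP(X)$.
For $A\in\Omega_L(X)$ the nef part of $K_X+A$ is orthogonal to $F$. It is not
zero, because no birational morphism pushes $\lambda F+N$ forward to zero. By
the Hodge index theorem it is a positive multiple of $F$, so
$\mu(A)\in\caC_L$. The same argument now shows that $|\caC_L\cap\caP(X)|$ is
contractible, and we take the union over $X$.
\end{proof}

\subsection{The cell of a del Pezzo surface}

Let $\sigma=(S,\mathrm{pt})$, where $S$ has degree $9-r$ and so Picard number
$r+1$. If $D\in\partial\Eff(S)$, then $-K_S+\epsilon D\in\Omega(S)$ for small
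$\epsilon>0$. By Lemma~\ref{mu} and \eqref{faces}, the cones $V_\tau$ with
$\tau\le\sigma$ form a finite simplicial fan with support $\partial\Eff(S)$.
This fan triangulates the $(r-1)$-sphere of rays in $\partial\Eff(S)$. Call
the triangulation $\Sigma(S)$. Its vertices are the $(-1)$-curves and the
conic bundle classes of $S$, and its face poset is opposite to
$\caP_{<\sigma}$. Hence $|\caP_{\le\sigma}|$ is an $r$-cell with boundary
$\Sigma(S)$.

\begin{prop}\label{cells}
The pair $(|\caP|,|\caC|)$ is a relative CW complex with one $r$-cell for each
del Pezzo model $S$ of degree $9-r$. The orientations of this cell correspond
$G$-equivariantly to those of $S$, in such a way that the cellular boundary
is given by \eqref{bdry}.
\end{prop}

\begin{proof}
Every simplex outside $|\caC|$ has a del Pezzo model as its largest vertex.
This gives the cell structure.

Given $o$, call a top simplex $(v_1,\dots,v_r)$ of $\Sigma(S)$ positive if
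$(-K_S)\wedge v_1\wedge\dots\wedge v_r$ is a positive multiple of $o$. Since
$-K_S$ is interior to $\Eff(S)$, this orients the sphere, and hence the cell.

The sphere is the union of the dual blocks of its vertices. The block of a
conic bundle class lies in $|\caC|$. The block of a $(-1)$-curve $E$ is the
cell of $S_E$. The projection $\Pic S\to\Pic S_E$ identifies the link of $E$
with $\Sigma(S_E)$ and sends $-K_S$ to $-K_{S_E}$. So
$(v_1,\dots,v_{r-1},E)$ is positive for $o$ exactly when the image of
$(v_1,\dots,v_{r-1})$ is positive for $o/E$. This gives \eqref{bdry} up to a
sign that depends only on $r$, which we absorb in the orientation of the
$r$-cells.
\end{proof}

\begin{eg}\label{low}
Most of the groups $C_r$ are easy to compute.

(a) The space $C_0$ is spanned by $\PP^2$. The exchange of the two factors
reverses the orientation of $\PP^1\times\PP^1$. So $C_1$ is spanned by the
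blow-up of $\PP^2$ in a point, and $\partial:C_1\to C_0$ is an isomorphism.

(b) For $r=2,3,4$ a projective transformation exchanges two of the blown-up
points and fixes the others. Hence $C_2=C_3=C_4=0$.

(c) The Geiser involution of a surface of degree two acts as $-1$ on the
lattice $K_S^\perp$, which has rank $7$. It reverses the orientation, so
$C_7=0$. The involution also exists in characteristic two, since a purely
inseparable double cover of $\PP^2$ has Picard number one.
\end{eg}

\section{Cycles from elliptic surfaces}\label{tori}

Let $r=6$ or $8$, and choose an orientation of each $T\in\caD_r$. Define an
integral cellular cochain $c_T$ on $(|\caP|,|\caC|)$ as follows. It is $\pm1$
on the cell of a model isomorphic to $T$, according to the orientation, and
it is $0$ on all other cells. It is well defined and $G$-invariant because
$T$ is orientable.

The cochain $c_T$ is a cocycle. For $r=8$ there are no cells of dimension
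$9$. For $r=6$ its coboundary is a $G$-invariant integral $7$-cochain, which
vanishes by Example~\ref{low}(c). Since $|\caP|$ is contractible, we obtain
classes $c_T\in H^r(G;\Z)$. At most one $c_T$ is nonzero on any cell, so
together they define a homomorphism
$$c_r:H_r(G;\Z)\longrightarrow\bigoplus_{T\in\caD_r}\Z .$$

\subsection{Cycles of degree eight}\label{eight}

Let $S$ be a del Pezzo model of degree one, and let $X$ be its blow-up at the
base point of $|-K_S|$. Every member of $|-K_S|$ is integral, because $-K_S$
is ample with square one. So $|-K_X|$ is a genus one fibration with integral
fibres. By adjunction the only curves of negative square on $X$ are
$(-1)$-curves, and these are the sections.

The Mordell--Weil group $\Lambda$ is isomorphic to $K_S^\perp$, the root
lattice $E_8$. (In particular the fibration is not quasi-elliptic.) It acts
on $X$ by translations, simply transitively on the sections, and inversion is
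also an automorphism of $X$. Two sections are disjoint if and only if their
difference is a root. See \cite{Sh}. We regard $\Lambda\cong\Z^8$ as a
subgroup of $G$.

Since $X$ has no curve of square less than $-1$, a birational morphism from
$X$ to a surface contracts a disjoint union of sections. For the same reason
every genus zero fibration on $X$ is a conic bundle. The surface $X$ is not
del Pezzo. On the other hand $X_E\cong S$ for every section $E$, so all
proper blow-downs of $X$ are del Pezzo.

Hence $\caP(X)$ is opposite to the face poset of the following simplicial
complex $\Sigma(X)$. Its vertices are the sections and the conic bundle
classes. A simplex consists of pairwise disjoint sections together with at
most one conic bundle class orthogonal to them. Thus $|\caP(X)|$ is the
barycentric subdivision of $\Sigma(X)$, and $|\caP_{\le\sigma}|$ is the dual
block of the simplex $\sigma$.

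\begin{lem}\label{manifold}
The group $\Lambda$ acts freely on $\Sigma(X)$. The quotient $Y$ is a closed
orientable $8$-manifold and a classifying space for $\Lambda$.
\end{lem}

\begin{proof}
The link of a section $E$ is the $7$-sphere $\Sigma(X_E)$. A conic bundle on
$X$ has eight singular fibres, each a pair of meeting $(-1)$-curves. Its link
is therefore the join of eight $0$-spheres, again a $7$-sphere. So
$\Sigma(X)$ is an $8$-manifold. It is contractible by
Proposition~\ref{contr}.

Suppose $u\in\Lambda$ stabilizes a simplex. Then a power of $u$ fixes a
vertex. If this vertex is a conic bundle class, a further power fixes each
component of its singular fibres. In either case a power of $u$ fixes a
section, so $u=0$. Hence $Y$ is a manifold and a classifying space for
$\Lambda$. It is closed and orientable because $H_8(Y;\Z)=\Z$.
\end{proof}

Let $T\in\caD_r$. By the description of the dual blocks, the restriction of
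$c_T$ to $\Lambda$ is Poincar\'e dual to a simplicial $(8-r)$-cycle $z_T$ on
$Y$. The cycle $z_T$ has coefficient $\pm1$ on each $\Lambda$-orbit of sets of
$9-r$ disjoint sections whose contraction is isomorphic to $T$. Its other
coefficients are zero.

\begin{proof}[Proof of Theorem~\ref{big} in degree $8$]
Let $S\in\caD_8$. The sections of $X$ form a single orbit, and contracting
any one of them gives $S$. So $z_S$ is a point with a sign, and $z_T=0$ for
every other $T\in\caD_8$. Thus $c_8$ sends the fundamental class of $\Lambda$
to $\pm[S]$. It follows that $c_8$ is a split surjection, which proves (a).
By \S\ref{review} the set $\caD_8$ has cardinality $|k|$. Since $|G|=|k|$,
this gives (b) in degree $8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{milnor}]
Represent a point $m\in M_8(\C)$ by eight points of $\PP^2$, the first four of
which form the standard frame. This makes the corresponding surface $S_m$ a
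model and identifies its Mordell--Weil group with $\Z^8$. We get a
homomorphism $\rho_m:\Z^8\to G$.

Make the same construction at the generic point of $M_8$ and spread it out.
On a nonempty Zariski open set $U$, the images under $\rho_m$ of the eight
generators are then given by triples of forms of fixed degrees whose
coefficients are regular in $m$. By the definition of the Euclidean topology
\cite{BF}, $\rho_m$ depends continuously on $m\in U(\C)$.

Since $U(\C)$ is path connected, the classes $(\rho_m)_*[\Z^8]$ all have the
same image under the comparison map. But their images under $c_8$ include
uncountably many different basis vectors, up to sign. Their differences
therefore span a subspace of uncountable dimension in the kernel.
\end{proof}

\subsection{Cycles of degree six}

Three pairwise disjoint sections of $X$ have the form $\{u,u+a,u+b\}$, where
$a$, $b$ and $a-b$ are roots. These roots span a sublattice $\Pi\subset\Lambda$
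of type $A_2$. For a given $\Pi$ there are exactly two $\Lambda$-orbits of
such triples, namely those of $\{0,a,b\}$ and $\{0,-a,-b\}$. Inversion
exchanges them, so they contract to the same cubic surface, which we call
$T_\Pi$.

\begin{lem}\label{distinct}
If $S$ is general, the surfaces $T_\Pi$ are orientable and pairwise
non-isomorphic.
\end{lem}

\begin{proof}
Each $\Pi$ defines a dominant morphism $\theta_\Pi:M_8\to M_6/W(E_6)$, so
orientability follows from \S\ref{review}. The group $W=W(E_8)$ permutes the
sublattices $\Pi$ transitively, and it preserves the equivalence relation
$\theta_\Pi=\theta_{\Pi'}$. We must show that this relation is equality.

Suppose that $\Pi\ne\Pi'$ are equivalent. The stabilizer of their class
contains the reflections in the roots of $\Pi\oplus\Pi^\perp$ and of
$\Pi'\oplus\Pi'^\perp$. These are different sublattices of index three, each
generated by roots. So these roots generate the lattice $E_8$, and their
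reflections generate $W$. Hence all the $\theta_\Pi$ coincide.

This would mean that any six out of eight general points of $\PP^2$ give the
same cubic surface. Replacing the points one at a time, we would find that
$\theta_\Pi$ is constant, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{big} in degree $6$]
Take $S$ as in Lemma~\ref{distinct} and put $T=T_\Pi$. The triangles of
$\Sigma(X)$ with vertices in $\Pi$ form the usual triangulation of a plane.
Their image in $Y$ is a $2$-torus made of two triangles. The cycle $z_T$ is
supported on these two triangles with coefficients $\pm1$, so it is a
fundamental cycle of this torus. Its homology class is
$\pm a\wedge b\in\bigwedge^2\Lambda$.

The lattice $\Pi$ has discriminant $3$, so it is primitive. Write
$\Lambda=\Pi\oplus\Lambda'$ as abelian groups. Then $c_T$ takes the value
$\pm1$ on the fundamental class of $\Lambda'\cong\Z^6$.

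As $S$ varies, $T$ runs through $|k|$ isomorphism classes. So $|k|$ of the
coordinates are nonzero on the image of $c_6\otimes\F$. Every vector in this
image has finite support, so the image has dimension at least $|k|$. The same
is then true of $H_6(G;\F)$, and the opposite inequality follows from
$|G|=|k|$.
\end{proof}

\section{Rational homology over $\overline\F_p$}\label{27}

In this section $k=\overline\F_p$.

\subsection{The 27-term functional equation}

\begin{prop}\label{onto}
The map $\partial:C_6\to C_5$ is surjective.
\end{prop}

\begin{proof}
Let $f:C_5\to\Q$ be a linear form with $f\circ\partial=0$. We show that $f=0$.

Present a marked cubic surface as the blow-up of $\PP^1\times\PP^1$ at
$$P_1=(0,0),\quad P_2=(1,1),\quad P_3=(\lambda,t),\quad
P_4=(\infty,\infty),\quad P_5=(x,y).$$
The points are in general position when no two lie on a ruling and no four
lie on a curve of bidegree $(1,1)$. Let $F$ and $H$ be the fibre classes of
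the first and second projections, let $E_i$ be the exceptional curves, and
put $o=F\wedge H\wedge E_1\wedge\dots\wedge E_5$.

Fix $\F_q\subset k$ with $q>270$. Put $M=M_6(\F_q)$ and
$$N=\{(\lambda,t)\in\F_q^2:\ \lambda,t\ne0,1,\ \lambda\ne t\}.$$
For fixed $(\lambda,t)\in N$, the point $(x,y)\in\F_q^2$ must avoid six lines
and the graphs of four M\"obius transformations. Hence
\begin{equation}\label{count}
\#\{(x,y):(\lambda,t,x,y)\in M\}\ge q^2-10q .
\end{equation}

For each of the $27$ classes $E$ of lines and each $m\in M$, put
$f_E(m)=f([S_E,o/E])$, where $S$ is the surface of $m$. The hypothesis on $f$
reads
\begin{equation}\label{eq27}
\sum_Ef_E=0 .
\end{equation}
The function $f_{E_5}=\varphi(\lambda,t)$ depends only on $(\lambda,t)\in N$.
Changing the marking by $w\in W(E_6)$ gives
\begin{equation}\label{equiv}
f_{wE}(m)=\det(w)\,f_E(mw).
\end{equation}
So the product $\langle f_E,f_{E'}\rangle=\sum_{m\in M}f_E(m)f_{E'}(m)$ depends
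only on the $W(E_6)$-orbit of $(E,E')$. A line is skew to $16$ lines and meets
$10$, and $W(E_6)$ is transitive on the ordered pairs of each kind. Taking
the product of \eqref{eq27} with $f_{E_5}$ we get
\begin{equation}\label{gram}
\langle f_{E_5},f_{E_5}\rangle+16\,\langle f_{E_5},f_{E_3}\rangle
+10\,\langle f_{E_5},f_{F-E_5}\rangle=0 .
\end{equation}

We bound the three terms from below. Put $\|\varphi\|^2=\sum_N\varphi^2$.
Recall that a symmetric matrix with nonnegative entries and row sums at most
$c$ has operator norm at most $c$.

\smallskip\noindent(i) By \eqref{count},
$\langle f_{E_5},f_{E_5}\rangle\ge(q^2-10q)\|\varphi\|^2$.

\smallskip\noindent(ii) Exchanging $P_1$ and $P_2$ in \eqref{equiv} gives
$\varphi(1-\lambda,1-t)=-\varphi(\lambda,t)$, so $\sum_N\varphi=0$. Exchanging
$P_3$ and $P_5$ gives $f_{E_3}=-\varphi(x,y)$. The complement of $M$ in
$N\times N$ is symmetric, and by \eqref{count} it has at most $10q$ points in
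each row. Therefore
$$\langle f_{E_5},f_{E_3}\rangle
=\sum_{(N\times N)\setminus M}\varphi(\lambda,t)\,\varphi(x,y)
\ge-10q\|\varphi\|^2 .$$

\smallskip\noindent(iii) Let $w\in W(E_6)$ be the involution that fixes
$F,E_1,E_2,E_3$ and sends
$$E_4\mapsto F-E_4,\qquad E_5\mapsto F-E_5,\qquad H\mapsto H+F-E_4-E_5 .$$
Its determinant is $+1$. The marking $mw$ has the same first projection as
$m$. In coordinates $(\xi,\eta)$ on $\PP^1\times\PP^1$, its second projection
is $z=(\xi-x)/(\eta-y)$. On the curves $E_1,E_2,E_3,F-E_4$ the function $z$
takes the values
$$z_1=\frac xy,\qquad z_2=\frac{1-x}{1-y},\qquad
z_3=\frac{\lambda-x}{t-y},\qquad z_4=\infty .$$
By \eqref{equiv} we have $f_{F-E_5}=\varphi(\lambda,t')$, where
$$t'=\frac{z_3-z_1}{z_2-z_1}
=\frac{1-y}{t-y}\cdot\frac{\lambda y-tx}{y-x}.$$

For $t,t'\in\F_q\setminus\{0,1,\lambda\}$ let $n_\lambda(t,t')$ be the number
of points of $M$ with these values of $\lambda,t,t'$. It is symmetric in $t$
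and $t'$ because $w^2=1$. For fixed $\lambda,t,y$ the map $x\mapsto t'$ is a
M\"obius transformation, since $y(1-y)(\lambda-t)\ne0$. Hence
$n_\lambda(t,t')\le q$. By \eqref{count} the nonnegative symmetric matrix
$\big(q-n_\lambda(t,t')\big)$ has row sums at most $10q$. It follows that
\begin{align*}
\langle f_{E_5},f_{F-E_5}\rangle
&=\sum_{\lambda,t,t'}n_\lambda(t,t')\,\varphi(\lambda,t)\,\varphi(\lambda,t')\\
&\ge q\sum_\lambda\Big(\sum_t\varphi(\lambda,t)\Big)^2-10q\|\varphi\|^2
\ \ge\ -10q\|\varphi\|^2 .
\end{align*}

Substituting the three bounds in \eqref{gram} gives
$(q^2-270q)\|\varphi\|^2\le0$. So $\varphi=0$ on $N$. Every del Pezzo surface
of degree four over $k$ is represented in $N$ for some such $q$, and hence
$f=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We use Harder's vanishing theorem \cite{Ha} in the following case. Let $R$ be
the ring of functions in $\F_q(t)$ that are regular outside a set of $s\ge1$
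places. Then $H_i(\SL_2(R);\Q)=0$ for $0<i<s$.

The group $\SL_2(k(t))$ is a directed union of such groups with $s\to\infty$,
so it is rationally acyclic. The map $\SL_2(k(t))\to\PGL_2(k(t))$ has finite
kernel, and its cokernel is an elementary abelian $2$-group. The group
$\PGL_2(k)$ is locally finite. By the Hochschild--Serre spectral sequence, $J$
is rationally acyclic.

By Proposition~\ref{contr} the equivariant homology groups are
$$H^G_*(|\caP|;\Q)=H_*(G;\Q),\qquad H^G_*(|\caC|;\Q)=H_*(J;\Q)=\Q .$$
Hence $H_i(G;\Q)=H_i^G(|\caP|,|\caC|;\Q)$ for $i>0$.

By Proposition~\ref{cells} the stabilizers of the relative cells are the
automorphism groups of del Pezzo surfaces. These are linear algebraic groups
over $\overline\F_p$, so they are locally finite and have no higher homology
with coefficients in any rational representation. The relative equivariant
homology is therefore the homology of the coinvariants of the cellular chain
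complex, which is $(C_\bullet,\partial)$. By Example~\ref{low} this complex is
$$C_8\longrightarrow0\longrightarrow C_6\stackrel\partial\longrightarrow C_5
\longrightarrow0\longrightarrow0\longrightarrow0\longrightarrow
\Q\stackrel{\sim}{\longrightarrow}\Q .$$
The theorem now follows from Proposition~\ref{onto}. \qed

\subsection{Some open problems}

We have not determined the rational homology of $\Cr_2(\C)$. Over $\C$ neither
$J$ nor $\PGL_3(\C)$ is rationally acyclic, and the counting argument of
Proposition~\ref{onto} is not available. Recall that the five-term equation
has no nonzero real solution over $\overline\F_p$, while over $\C$ it is
solved by the Bloch--Wigner dilogarithm. This motivates the first question
below.

\begin{prob}
\begin{description}
\item[{\rm(1)}] Find all measurable real solutions of the $27$-term equation
\eqref{eq27} over $\C$. Each of them defines a class in $H^5(\Cr_2(\C);\R)$.
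\item[{\rm(2)}] Is $H_6(\Cr_2(\overline\F_p);\Q)$ spanned by the classes of
free abelian subgroups, as $H_8$ is?
\item[{\rm(3)}] Determine the torsion in $H_*(\Cr_2(\overline\F_p);\Z)$.
\end{description}
\end{prob}

\begin{thebibliography}{99}
\bibitem{BF} J.~Blanc and J.-P.~Furter, Topologies and structures of the
Cremona groups, {\em Ann. of Math.} 178 (2013).
\bibitem{CL} S.~Cantat and S.~Lamy, Normal subgroups in the Cremona group,
{\em Acta Math.} 210 (2013).
\bibitem{CD} D.~Cerveau and J.~D\'eserti, {\em Transformations birationnelles
de petit degr\'e}, Soc. Math. France, 2013.
\bibitem{De} M.~Demazure, Surfaces de Del Pezzo II--V, in {\em Lecture Notes
in Math.} 777, Springer, 1980.
\bibitem{DO} I.~Dolgachev and D.~Ortland, Point sets in projective spaces and
theta functions, {\em Ast\'erisque} 165 (1988).
\bibitem{Ga} H.~Garland, $p$-adic curvature and the cohomology of discrete
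subgroups of $p$-adic groups, {\em Ann. of Math.} 97 (1973).
\bibitem{HM} C.~Hacon and J.~McKernan, The Sarkisov program,
{\em J. Algebraic Geom.} 22 (2013).
\bibitem{Ha} G.~Harder, Die Kohomologie $S$-arithmetischer Gruppen \"uber
Funktionenk\"orpern, {\em Invent. Math.} 42 (1977).
\bibitem{He} He, arXiv preprint on syzygies of Mori fibre spaces and the
homology of Cremona groups. (Cited from memory, for credit only.)
\bibitem{Ka} A.-S.~Kaloghiros, Relations in the Sarkisov program,
{\em Compos. Math.} 149 (2013).
\bibitem{KM} J.~Koll\'ar and S.~Mori, {\em Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.
\bibitem{LZ} S.~Lamy and S.~Zimmermann, Signature morphisms from the Cremona
group over a non-closed field, {\em J. Eur. Math. Soc.} 22 (2020).
\bibitem{Ma} Yu.~I.~Manin, {\em Cubic forms}, 2nd ed., North-Holland, 1986.
\bibitem{Mc} M.~C.~McCord, Singular homology groups and homotopy groups of
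finite topological spaces, {\em Duke Math. J.} 33 (1966).
\bibitem{Mi} J.~Milnor, On the homology of Lie groups made discrete,
{\em Comment. Math. Helv.} 58 (1983).
\bibitem{Sh} T.~Shioda, On the Mordell--Weil lattices,
{\em Comment. Math. Univ. St. Pauli} 39 (1990).
\bibitem{Su} A.~Suslin, On the $K$-theory of algebraically closed fields,
{\em Invent. Math.} 73 (1983).
\bibitem{Ta} H.~Tanaka, Minimal models and abundance for positive
characteristic log surfaces, {\em Nagoya Math. J.} 216 (2014).
\end{thebibliography}

\end{document}
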